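\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Problem}[equation]{Problem}
\newtheorem*{ThmA}{Theorem \ref{thm:strong}}
\newtheorem*{ThmB}{Theorem \ref{thm:split}}
\newtheorem*{ThmC}{Theorem \ref{thm:vanish}}
\newtheorem*{ThmD}{Theorem \ref{thm:explicit}}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fa}{\mathfrak a}
\newcommand{\m}{\mathfrak m}
\newcommand{\CC}{\mathbb C}
\newcommand{\bH}{\mathbf H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
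\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\dd}{\mathrm d}
\newcommand{\db}{\bar\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\imag}{\mathrm{im}}
\newcommand{\wt}{\mathrm{wt}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[A strong Macdonald theorem for Kac-Moody groups]{A strong Macdonald theorem for Kac-Moody groups and the Dolbeault cohomology of their flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The strong Macdonald conjecture, proved by Fishel, Grojnowski and Teleman, describes the Lie algebra cohomology behind the affine constant term identity. We prove its analogue for every symmetrizable Kac-Moody algebra. In indefinite type the cohomology lives in degrees $0$ and $1$, and both groups are spaces of invariant polynomials. Their dimensions form a $t$-deformation of root multiplicities with nonnegative coefficients. We apply this to the Dolbeault cohomology $H^q(X,\Omega^p)$ of the flag variety. It vanishes for $q>p$, and it is the tensor product of the Schubert classes with an algebra whose Euler characteristic gives the correction factor $\m$. We compute it for $p\le1$, and for all $p$ at the minimal imaginary weights.
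\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

Let $\fg$ be a symmetrizable Kac-Moody algebra with positive roots $\Phi^+$, positive nilpotent part $\fn$ and Weyl group $W$. Put:
\[
\Delta_t=\prod_{\alpha\in\Phi^+}(1-te^\alpha)^{\mult\alpha},\qquad \Delta=\Delta_1,\qquad P(t)=\sum_{w\in W}t^{\ell(w)}.
\]
For finite $W$, Macdonald \cite{Mac72} showed that the $W$-translates of $\Delta_t/\Delta$ sum to $P(t)$. In general one has:
\begin{equation}\label{eq:mdef}
\sum_{w\in W}w\left(\frac{\Delta_t}{\Delta}\right)=P(t)\,\m^{-1}\,\frac{\Delta_{t,\imag}}{\Delta_{\imag}},
\end{equation}
where the subscript restricts a product to imaginary roots. This equation defines the correction factor $\m$ studied by Muthiah, Pusk\'as and Whitehead \cite{MPW}. In affine type $\m$ is determined by the constant term of $\Delta/\Delta_t$ \cite{Mac03}, which was evaluated by Cherednik \cite{Che}.

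Both series are Euler characteristics. The ratio $\Delta/\Delta_t$ comes from the cohomology of $\fn$ with coefficients in polynomial functions on $\fn$. The left side of \eqref{eq:mdef} comes from the Dolbeault cohomology of the flag variety. This paper studies the cohomology groups themselves, in all symmetrizable types. We first recall what is known.

\subsubsection{The strong Macdonald conjecture}
Hanlon and Feigin conjectured that the constant term identity reflects the freeness of a cohomology algebra. Fishel, Grojnowski and Teleman \cite{FGT} proved this by finding the harmonic cocycles for a K\"ahler metric. The version for $H^*(\fn;S\fn^*)$ is due to Frenkel and Teleman \cite{FT} in untwisted affine type, and to Slofstra \cite{Slo2} in twisted type. Slofstra \cite{Slo1} also computed the relevant Laplacian for all symmetrizable $\fg$. It contains a term that involves the invariant form on the Cartan subalgebra. That form is indefinite beyond affine type, and his vanishing results there require affine support.

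\subsubsection{Hodge theory of flag varieties}
The Dolbeault cohomology of untwisted affine flag varieties is computed in \cite{FGT}, and it is much larger than the Betti cohomology. In \cite{MPW} the Dolbeault cohomology of general Kac-Moody flag varieties is proposed as the setting for a strong Macdonald conjecture. To our knowledge, only the Euler characteristic has been studied in indefinite type \cite{Vis,MPW,LLO}.

\subsubsection{Positivity}
Write $\m=\prod_{\lambda,n}(1-t^ne^\lambda)^{-m(\lambda,n)}$. By \cite{MPW}, we have $\sum_n m(\lambda,n)t^n=(1-t)^2\chi_\lambda(t)$ for a polynomial $\chi_\lambda$ with $\chi_\lambda(0)=\mult\lambda$. The coefficients of $\chi_\lambda$ are nonnegative in affine type, but not in general. That paper raises the possibility that affine positivity survives in some other form.

\subsection{Our work}
Let $\cA$ be the set of antidominant elements of the positive root cone $Q^+$. For $\lambda\in\cA$ define:
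\[
\cM^{k,m}_\lambda=H^k(\fn;S^m\fn^*)_{-\lambda},\qquad \cI^m_\lambda=\cM^{0,m}_\lambda,\qquad E_\lambda(t)=\sum_m\dim\cI_\lambda^{m+1}\,t^m.
\]
Thus $\cI^m_\lambda$ is the space of $\fn$-invariant polynomials on $\fn$ of degree $m$ and weight $-\lambda$. Let $c_\lambda(t)$ be the coefficient of $e^\lambda$ in $\Delta/\Delta_t$. In affine type $\cA$ consists of the multiples of the minimal imaginary root $\delta$, and $\sum_{\lambda\in\cA}c_\lambda e^\lambda$ is Macdonald's constant term. We call $\lambda\in\cA$ \emph{indefinite} if its support is a connected diagram of indefinite type.

\begin{ThmA}
Let $\lambda$ be indefinite. Then $\cM^{k,m}_\lambda=0$ for $k\ge2$, and $f\mapsto\dd f$ induces an isomorphism $\cI^{m+1}_\lambda\cong\cM^{1,m}_\lambda$. Consequently:
\[
c_\lambda(t)=(t-1)E_\lambda(t),\qquad E_\lambda(1)=\sum_{n\mid\lambda}\mult(\lambda/n).
\]
\end{ThmA}

With the affine theorem and the K\"unneth formula, this gives the dimension of every $\cM^{k,m}_\lambda$ for every symmetrizable $\fg$. It also gives a positive answer to the question above. For indivisible $\lambda$, the polynomial $E_\lambda(t)$ has nonnegative coefficients summing to $\mult\lambda$, and it is computed by a finite formula. Its untwisted affine counterpart $E_\delta(t)$ lists the exponents of the underlying simple Lie algebra.

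Now let $X$ be Kashiwara's flag variety of $\fg$, and put $\bH^{p,q}=H^q(X,\Omega^p)$. The weight zero part $\bH_0$ has a basis of Schubert classes, so its Poincar\'e series is $P(t)$. The next theorem lifts \eqref{eq:mdef} to cohomology.

\begin{ThmB}
There is a bigraded $\fg$-stable subalgebra $\cH\subset\bH$ such that multiplication gives an isomorphism $\bH_0\otimes\cH\cong\bH$, and:
\[
\sum_{p,q}(-1)^{p+q}t^p\ch\cH^{p,q}=\m^{-1}\frac{\Delta_{t,\imag}}{\Delta_{\imag}}.
\]
\end{ThmB}

Our main geometric result is that the Hodge theorem fails on one side of the diagonal only.

\begin{ThmC}
For every symmetrizable $\fg$, we have $H^q(X,\Omega^p)=0$ for $q>p$.
\end{ThmC}

The classes that violate the Hodge theorem first arise from invariant polynomials. Let $I$ index the simple roots, and let $L(\mu)$ be the irreducible module of highest weight $\mu$.

\begin{ThmD}
We have $H^0(X,\mathcal O)=\CC$ and $H^0(X,\Omega^p)=0$ for $p>0$. Moreover:
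\[
H^1(X,\Omega^1)\cong\CC^{I}\oplus\bigoplus_\lambda L(-\lambda)\otimes\cI^2_\lambda,
\]
where $\lambda$ runs over the nonzero elements of $\cA$ with connected support. If $\lambda$ is minimal in $\cA\setminus\{0\}$, then $\cH^{p,p}_{-\lambda}\cong\cH^{p+1,p}_{-\lambda}\cong\cI^{p+1}_\lambda$, and all other $\cH^{p,q}_{-\lambda}$ vanish.
\end{ThmD}

In \S\ref{sect:laplacian} we prove a formula for the Laplacian, which in substance is that of \cite{FGT,Slo1}. The first new step is in \S\ref{sect:strong}. There we show that the Cartan term is a sum of squares at antidominant weights, and we find its kernel. The second new step, in \S\ref{sect:vanishing}, passes from Lie algebra cohomology to $X$ by letting vector fields act by contraction on a Cousin complex. Consequences for $\m$ are drawn in \S\ref{sect:consequences}.

\subsection{Further directions}
We do not determine all the Dolbeault groups. For $1\le q\le p$ and $p\ge2$, we have no closed formula at the weights that are not minimal.

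\begin{Problem}
Describe generators and relations for the algebra $\cH$.
\end{Problem}

Our argument uses an invariant Hermitian form, so it says nothing about non-symmetrizable algebras.

\begin{Problem}
Decide whether Theorem \ref{thm:strong} holds for all generalized Cartan matrices.
\end{Problem}

\section{Preliminaries and Notation}\label{sect:prelim}

\subsection{Antidominant vectors}
We follow \cite{Kac}. Write $\alpha_j$ for the simple roots, $s_j$ for the simple reflections, and $e_j,f_j$ for the Chevalley generators. Fix an invariant form with $(\alpha_j,\alpha_j)>0$, and use it to identify $\fh$ with $\fh^*$. For $\lambda=\sum\lambda_j\alpha_j$ and $K\subset I$, put $\lambda_K=\sum_{j\in K}\lambda_j\alpha_j$. The symbols $Q_K,\Phi_K,\fn_K,\fb_K$ refer to the subdiagram $K$, and $\fg_K$ is generated by $\fh$ and the $e_j,f_j$ with $j\in K$.

By definition $\cA=\{\lambda\in Q^+:(\lambda,\alpha_j)\le0\text{ for all }j\}$. If $\lambda\in\cA$, then $w\lambda\ge\lambda$ for all $w\in W$. If $K$ is a connected component of the support of $\lambda$, then $\lambda_K\in\cA$. By \cite[Theorem 4.3]{Kac}, either $\lambda_K$ is indefinite, or $K$ is affine and $\lambda_K$ is a multiple of its minimal imaginary root.

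\begin{Lemma}\label{lem:finite}
Let $\lambda$ be indefinite with support $K$. Then $J=\{j\in K:(\lambda,\alpha_j)=0\}$ is of finite type.
\end{Lemma}

\begin{proof}
We have $J\ne K$, because $K$ is not affine. So each component $J'$ of $J$ has a neighbor in $K\setminus J$. Hence $(\lambda_{J'},\alpha_j)\ge0$ for all $j\in J'$, with at least one strict inequality. Now apply \cite[Theorem 4.3]{Kac}.
\end{proof}

\subsection{Modules and cohomology}
Duals are graded duals. For a module $V$ with finite-dimensional weight spaces and weights in $-Q^+$, put $\ch V=\sum_\lambda\dim V_{-\lambda}\,e^\lambda$. If such a $V$ is integrable, it is a direct sum of modules $L(-\mu)$ with $\mu\in\cA$ \cite[Theorem 10.7]{Kac}. By \cite{GL}, the weights of $H^k(\fn;L(-\mu))$ are the $w(\rho-\mu)-\rho$ with $\ell(w)=k$. Such a weight is dominant only for $w=1$. Therefore, for integrable $V$ and $\lambda\in\cA$:
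\begin{equation}\label{eq:GL}
H^k(\fn;V)_{-\lambda}=0\quad\text{for }k>0.
\end{equation}

The complex $\Lambda\fn^*\otimes S\fn^*$ computes $\cM_\lambda$, so:
\begin{equation}\label{eq:euler}
c_\lambda(t)=\sum_{k,m}(-1)^kt^m\dim\cM^{k,m}_\lambda.
\end{equation}
In weight $-\lambda$ this complex involves only the roots supported on the support of $\lambda$. Hence $\cM_\lambda=\bigotimes_K\cM_{\lambda_K}$, where $K$ runs over the components of the support.

\subsection{The affine case}
We use the affine strong Macdonald theorem in the following form.

\begin{Theorem}[\cite{FT}, {\cite[\S2.3]{Slo2}}]\label{thm:affine}
Let $K$ be an affine diagram, twisted or not, with minimal imaginary root $\delta$. Then $\cE=\bigoplus_{n\ge0}\cM_{n\delta}$ is a free graded-commutative algebra. Its generators come in pairs, one in $\cM^{0,m+1}_{n\delta}$ and one in $\cM^{1,m}_{n\delta}$, with $m,n\ge1$.
\end{Theorem}

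\section{A Formula for the Laplacian}\label{sect:laplacian}

Throughout \S\ref{sect:laplacian} and \S\ref{sect:strong}, $V=L(-\mu)$ for some $\mu\in\cA$.

\subsection{Cochains as differential forms}
Let $\dagger$ be the antilinear anti-automorphism of $\fg$ that exchanges $e_j$ with $f_j$ and fixes the real form of $\fh$. The Hermitian form $\langle x,y\rangle=(x,y^\dagger)$ is positive definite on each root space. The module $V$ also carries a positive definite Hermitian form. For both forms, $x^\dagger$ is adjoint to $x$ \cite[Theorem 11.7]{Kac}.

Choose an orthonormal basis of root vectors $x_a$ of $\fn$ with real structure constants, $[x_a,x_b]=\sum_cf^c_{ab}x_c$. Let $\gamma_a=\sum_j\gamma_{a,j}\alpha_j$ be the weight of $x_a$, and put $h_a=\height\gamma_a$ and $y_a=x_a^\dagger$. Adjointness gives:
\begin{equation}\label{eq:bracket}
[x_a,y_b]=\delta_{ab}\gamma_a-\sum_e\left(f^a_{be}x_e+f^b_{ae}y_e\right).
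\end{equation}

Let $z_a$ be the coordinates on $\fn$, and put $\theta_a=\dd z_a$ and $\psi_a=\theta_a/h_a$. All three have weight $-\gamma_a$. Let $\Omega=\CC[z]\otimes\Lambda[\theta]\otimes V$ be the space of $V$-valued polynomial forms on $\fn$. The element $x_a$ acts on $\Omega$ by the derivation $L_a$ that equals $x_a$ on $V$ and satisfies:
\[
L_az_c=-\sum_bf^c_{ab}z_b,\qquad L_a\theta_c=-\sum_bf^c_{ab}\theta_b.
\]
Put $\db=\sum_a\psi_aL_a$. Since $h_c=h_a+h_b$ whenever $f^c_{ab}\ne0$, we have $\db\psi_c=-\frac12\sum f^c_{ab}\psi_a\psi_b$. So $(\Omega,\db)$ is the Chevalley-Eilenberg complex of $\fn$ with coefficients in $S\fn^*\otimes V$, with the $\psi_a$ as the exterior generators.

Write $\partial_a=\partial/\partial z_a$ and $\tau_a=\partial/\partial\theta_a$. Give $\Omega$ the positive definite inner product that extends the one on $V$ and satisfies $z_a^*=\partial_a$ and $\psi_a^*=\tau_a$. Thus $\|z_a\|^2=1$ and $\|\theta_a\|^2=h_a$. Finally, define:
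\[
\iota_a=\sum_{b,d}f^b_{ad}\,z_d\tau_b,\qquad \kappa_j=\sum_a\gamma_{a,j}\,z_a\tau_a.
\]
These are the contractions with the vector fields by which $x_a$ and the $j$th fundamental coweight act on $\fn$. They anticommute with one another. Each weight space of $\Omega$ is finite-dimensional, and on it all the sums below are finite.

\subsection{The identity}
The following is a form of Nakano's identity; compare \cite[\S3]{FGT} and \cite[\S4]{Slo1}. We prove it directly because we need its exact shape.

\begin{Proposition}\label{prop:laplacian}
For $\phi\in\Omega_{-\lambda}$ we have:
\[
\|\db\phi\|^2+\|\db^*\phi\|^2=\sum_a\frac1{h_a}\|L_a\phi\|^2+\sum_a\|\iota_a\phi\|^2+\cQ(\phi),
\]
where:
\[
\cQ(\phi)=\sum_{i,j}(\alpha_i,\alpha_j)\langle\kappa_i\phi,\kappa_j\phi\rangle-\sum_a(\lambda,\gamma_a)\|\tau_a\phi\|^2.
\]
\end{Proposition}

\begin{proof}
Let $\square=\db\db^*+\db^*\db$. We have $\db^*=\sum_bL_b^*\tau_b$ and $\tau_b\psi_a+\psi_a\tau_b=\delta_{ab}/h_a$, so:
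\[
\square=\sum_ah_a^{-1}L_a^*L_a+\sum_{a,b}\left(\psi_aL_aL_b^*\tau_b-L_b^*\psi_a\tau_bL_a\right).
\]
In the last term, use $[\tau_b,L_a]=-\sum_df^d_{ab}\tau_d$ and $[L_b^*,\psi_a]=-\sum_cf^c_{ba}\psi_c$ to move $\psi$ to the left and $\tau$ to the right. With $\wt$ denoting the weight operator, the result is:
\begin{equation}\label{eq:box}
\square=\sum_ah_a^{-1}L_a^*L_a+\sum_{a,b}\psi_aR_{ab}\tau_b+\sum_a\psi_a(\gamma_a,\wt)\tau_a+\sum_{a,b,c,e}f^a_{ec}f^b_{ec}\,\psi_a\tau_b,
\end{equation}
where:
\[
R_{ab}=[L_a,L_b^*]+\sum_e\left(f^a_{be}L_e+f^b_{ae}L_e^*\right)-\delta_{ab}(\gamma_a,\wt).
\]
The operator $R_{ab}$ is a derivation. It is zero on $V$ by \eqref{eq:bracket}, and it preserves the span of the $z_c$ and the span of the $\theta_c$. Hence:
\[
R_{ab}=\sum_{c,d}\left(r\,z_d\partial_c+s\,\psi_d\tau_c\right),\qquad r=\langle R_{ab}z_c,z_d\rangle,\quad s=\langle R_{ab}\theta_c,\theta_d\rangle.
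\]

To compute $r$ and $s$, fix $a,b,c,d$ and put:
\[
T=\sum_ef^e_{bc}f^e_{ad},\quad A=\sum_ef^c_{ae}f^d_{be},\quad B=\sum_ef^a_{ce}f^b_{de},\quad F=\delta_{ac}\delta_{bd}(\gamma_a,\gamma_b).
\]
A prime denotes the exchange of $b$ and $c$, so $T'=-T$. We may assume $\gamma_a+\gamma_d=\gamma_b+\gamma_c$, since otherwise all these quantities vanish. The Jacobi identity gives:
\[
T=\langle[y_a,[x_b,x_c]],x_d\rangle=\langle[y_a,x_c],[y_b,x_d]\rangle-\langle[y_a,x_b],[y_c,x_d]\rangle.
\]
By \eqref{eq:bracket}, this says:
\begin{equation}\label{eq:jacobi}
T=(A+B+F)-(A'+B'+F').
\end{equation}
The adjoint operators are given by $L_b^*z_c=-\sum_ef^e_{bc}z_e$ and $L_b^*\theta_c=-\sum_e(h_c/h_e)f^e_{bc}\theta_e$. Substituting in $R_{ab}$, we find:
\begin{align*}
r&=T-A+A'+B'+F',\\
s&=\frac{h_ch_d}{h_b+h_c}\,T-(h_c-h_a)A+h_cA'+h_dB'+h_dF'.
\end{align*}
By \eqref{eq:jacobi} we get $r=B+F$. Using $h_a+h_d=h_b+h_c$, we also get:
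\[
s-s'=h_d\,(T-A+A'-B+B'-F+F')=0.
\]
So $s$ is symmetric in $b$ and $c$, and $\sum s\,\psi_a\psi_d\tau_c\tau_b=0$.

It remains to collect the terms of \eqref{eq:box} that come from $r$. First:
\[
\sum B\,\psi_az_d\partial_c\tau_b+\sum f^a_{ec}f^b_{ec}\,\psi_a\tau_b=\sum_e\iota_e^*\iota_e.
\]
Second:
\[
\sum F\,\psi_az_d\partial_c\tau_b=\sum_{i,j}(\alpha_i,\alpha_j)\kappa_i^*\kappa_j-\sum_a(\gamma_a,\gamma_a)\psi_a\tau_a.
\]
On $\Omega_{-\lambda}$ the third term of \eqref{eq:box} is $\sum_a(\gamma_a,\gamma_a-\lambda)\psi_a\tau_a$. Adding these three expressions proves the formula.
\end{proof}

\section{The Strong Macdonald Theorem}\label{sect:strong}

\subsection{The Cartan term is a sum of squares}
Let $\lambda\in Q^+$ have support $K$. For $j\in K$, define an operator on $\Omega_{-\lambda}$ by:
\[
\nu_j=\lambda_j-\sum_a\gamma_{a,j}\,z_a\partial_a.
\]
It records the coefficient of $-\alpha_j$ in the weight of the factors from $\Lambda[\theta]\otimes V$. Since the weights of $V$ lie in $-Q^+$, we have $\nu_j\ge0$. If $\nu_ju=0$, then $\tau_au=0$ whenever $\gamma_{a,j}>0$.

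\begin{Lemma}\label{lem:squares}
Let $\phi\in\Omega_{-\lambda}$, and put $u_j=\kappa_j\phi/\lambda_j$ for $j\in K$. Then, with $i,j$ running over $K$:
\[
\cQ(\phi)=-\sum_{i<j}(\alpha_i,\alpha_j)\lambda_i\lambda_j\|u_i-u_j\|^2-\sum_j(\lambda,\alpha_j)\Big(\sum_a\gamma_{a,j}\|\tau_a\phi-\partial_au_j\|^2+\langle\nu_ju_j,u_j\rangle\Big).
\]
\end{Lemma}

\begin{proof}
Expanding the squares gives:
\[
\sum_{i,j}(\alpha_i,\alpha_j)\lambda_i\lambda_j\langle u_i,u_j\rangle=\sum_j(\lambda,\alpha_j)\lambda_j\|u_j\|^2-\sum_{i<j}(\alpha_i,\alpha_j)\lambda_i\lambda_j\|u_i-u_j\|^2.
\]
(The scalar version of this identity is familiar from Kac's work on the fundamental set of a quiver \cite{Kac80}.) Next, we have:
\[
\sum_a\gamma_{a,j}\langle\tau_a\phi,\partial_au_j\rangle=\langle\kappa_j\phi,u_j\rangle=\lambda_j\|u_j\|^2,\qquad \sum_a\gamma_{a,j}\|\partial_au_j\|^2=\langle(\lambda_j-\nu_j)u_j,u_j\rangle.
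\]
So the large bracket in the statement equals $\sum_a\gamma_{a,j}\|\tau_a\phi\|^2-\lambda_j\|u_j\|^2$, and the lemma follows.
\end{proof}

For $\lambda\in\cA$, every term in Proposition \ref{prop:laplacian} and Lemma \ref{lem:squares} is nonnegative. A form is therefore harmonic exactly when it makes each term vanish.

\subsection{Harmonic forms}

\begin{Lemma}\label{lem:horizontal}
Let $J\subset I$ be of finite type, and let $\omega\in\Omega$ be a $k$-form with $k>0$. Suppose that $\iota_a\omega=0$ for all $a$, that $\kappa_j\omega=0$ for $j\in J$, and that $\tau_a\omega=0$ for $\gamma_a\notin Q_J$. Then $\omega=0$.
\end{Lemma}

\begin{proof}
Let $y\in\fn$, and let $y_J$ be its image under the homomorphism $\fn\to\fn_J$. By the third hypothesis, the value of $\omega$ at $y$ is an alternating form on $\fn_J$. By the first two, it is killed by contraction with $[\fb_J,y_J]$. For generic $y$ the element $y_J$ is a principal nilpotent, and then $[\fb_J,y_J]=\fn_J$ \cite{Kos}. So $\omega$ vanishes on a dense set.
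\end{proof}

\begin{Proposition}\label{prop:vanishing}
Let $\lambda$ be indefinite and let $\mu\in\cA$. Then $H^k(\fn;S\fn^*\otimes L(-\mu))_{-\lambda}=0$ for $k\ge2$.
\end{Proposition}

\begin{proof}
Let $K$ and $J$ be as in Lemma \ref{lem:finite}. The complex $\Omega_{-\lambda}$ is finite-dimensional, so each class has a unique harmonic representative. Since $K$ is connected, Proposition \ref{prop:laplacian} and Lemma \ref{lem:squares} show that $\phi$ is harmonic if and only if:
\begin{enumerate}[(H1)]
\item $L_a\phi=0$ and $\iota_a\phi=0$ for all $a$;
\item the form $u=\kappa_j\phi/\lambda_j$ is independent of $j\in K$;
\item for $j\in K\setminus J$, we have $\nu_ju=0$, and $\tau_a\phi=\partial_au$ whenever $\gamma_{a,j}>0$.
\end{enumerate}
Let $\phi$ be a harmonic $k$-form with $k\ge1$. If $u=0$, then $\phi$ satisfies the hypotheses of Lemma \ref{lem:horizontal}, so $\phi=0$. Thus $\phi\mapsto u$ is injective.

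The $(k-1)$-form $u$ always satisfies the three conditions of Lemma \ref{lem:horizontal}. Indeed, $\iota_au=0$ by (H1) and anticommutativity, $\kappa_ju=\kappa_j^2\phi/\lambda_j=0$ by (H2), and the third condition follows from $\nu_ju=0$ in (H3). So if $k\ge2$, then $u=0$ and $\phi=0$.
\end{proof}

\begin{Theorem}\label{thm:strong}
Let $\lambda$ be indefinite. Then $\cM^{k,m}_\lambda=0$ for $k\ge2$, and $f\mapsto\dd f$ induces an isomorphism $\cI^{m+1}_\lambda\cong\cM^{1,m}_\lambda$. Moreover, $c_\lambda(t)=(t-1)E_\lambda(t)$ and $E_\lambda(1)=\sum_{n\mid\lambda}\mult(\lambda/n)$.
\end{Theorem}

\begin{proof}
Take $V=\CC$ above. The vanishing is Proposition \ref{prop:vanishing}. If $f\in\cI^{m+1}_\lambda$, then $\phi=\dd f$ satisfies (H1)--(H3) with $u=f$. Conversely, let $\phi$ be a harmonic $1$-form. The commutator $[L_a,\kappa_j]$ is a multiple of $\iota_a$, so (H1) shows that $u$ is invariant. Then $\phi$ and $\dd u$ are harmonic forms with the same $u$, so they are equal. This proves the isomorphism.

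The formula for $c_\lambda$ now follows from \eqref{eq:euler}. Finally, $E_\lambda(1)=c_\lambda'(1)$, and the derivative of $\Delta/\Delta_t$ at $t=1$ is $\sum_{\alpha}\mult(\alpha)\,e^\alpha/(1-e^\alpha)$.
\end{proof}

Symmetrization identifies $S\fn$ with the enveloping algebra $U=U(\fn)$ as an $\fn$-module. So the theorem also says that, for indefinite $\lambda$, the cocenter $U/[U,U]$ has dimension $\sum_{n\mid\lambda}\mult(\lambda/n)$ in weight $\lambda$.

\section{Dolbeault Cohomology and the Factor $\m$}\label{sect:dolbeault}

\subsection{The flag variety}
Let $X=G/B^-$ be the thick flag variety of Kashiwara \cite{Kas}; see also \cite[\S2]{KS} and \cite[\S4]{KT}. Let $N$ be the pro-unipotent group attached to $\fn$, and put $\Phi_w=\Phi^+\cap w\Phi^-$. We use the following facts from these sources.
\begin{enumerate}[(i)]
\item $X$ is a separated scheme on which $\fg$ acts by vector fields. The action of each simple root $\mathfrak{sl}_2$ integrates to $SL_2$.
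\item The $N$-orbits are cells $X_w$ for $w\in W$, and $\overline{X_w}=\bigsqcup_{v\ge w}X_v$. A finite open union of cells is quasi-compact. It is stable under the $i$th copy of $SL_2$ if its index set is stable under left multiplication by $s_i$.
\item $X_w$ has an open neighborhood $U_w\cong N_w\times\mathbb A^{\ell(w)}$, in which $X_w=N_w\times\{0\}$. Here $N_w\subset N$ is the subgroup attached to $\fn\cap w\fn$, acting by left translation on the first factor. The coordinates $v_\alpha$ on the second factor have weights $\alpha\in\Phi_w$.
\item For $J\subset I$ of finite type there is a $\fg$-equivariant, locally trivial fibration $\pi_J:X\to X^J$, whose fiber is the flag variety of $J$. The base has cells as in (ii) and (iii), indexed by the minimal representatives of $W/W_J$.
\end{enumerate}
As in \cite{FGT}, Dolbeault cohomology means the cohomology $\bH^{p,q}=H^q(X,\Omega^p)$ of the sheaves of algebraic $p$-forms.

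\subsection{The Cousin complex}
By (iii), the local cohomology of $\Omega^*$ along $X_w$ is concentrated in degree $\ell(w)$, where it equals:
\begin{equation}\label{eq:cell}
\cC_w=\Omega^*(N_w)\otimes\mathcal D_w,\qquad \mathcal D_w=\bigotimes_{\alpha\in\Phi_w}\left(v_\alpha^{-1}\CC[v_\alpha^{-1}]\otimes\Lambda[\dd v_\alpha]\right).
\end{equation}
Let $\cC^{p,q}$ be the sum of the $p$-form parts of the $\cC_w$ with $\ell(w)=q$. Filtering $X$ by the codimension of the cells gives the Cousin complex $\cC^{p,\bullet}$ \cite{Kem}, whose cohomology is $\bH^{p,\bullet}$.

The same filtration shows that $\bH^{p,q}$ can be computed on any finite open union of cells that contains those of codimension at most $q+1$. By (ii) this union may be chosen stable under a given $SL_2$, so $\bH^{p,q}$ is an integrable $\fg$-module. By \eqref{eq:cell}, its weights lie in $-Q^+$ and have finite multiplicity. It is therefore a direct sum of modules $L(-\lambda)$ with $\lambda\in\cA$.

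Two more facts can be read off from \eqref{eq:cell}. First, the weight $-\lambda$ occurs in $\cC^{p,q}$ only if $q\le p+\height\lambda$. Second, the weight zero part of $\cC_w$ is spanned by $\xi_w=\prod\dd v_\alpha/v_\alpha$, which has bidegree $(\ell(w),\ell(w))$. So the differential vanishes on the weight zero part $\cC_0$, and the Schubert classes $\xi_w$ form a basis of $\bH_0$.

\subsection{Splitting off the Schubert classes}
Write $\pi_i=\pi_{\{i\}}$, and let $\cH$ be the intersection of the images of the maps $\pi_i^*$ in $\bH$.

\begin{Theorem}\label{thm:split}
Multiplication gives an isomorphism $\bH_0\otimes\cH\cong\bH$, and:
\[
\sum_{p,q}(-1)^{p+q}t^p\ch\cH^{p,q}=\m^{-1}\frac{\Delta_{t,\imag}}{\Delta_{\imag}}.
\]
\end{Theorem}

\begin{proof}
We use divided differences as in \cite{BGG}, and the argument familiar from Hopf modules.

Let $J$ be of finite type. Choose polynomials in the Chern classes of homogeneous line bundles that restrict to a basis of the cohomology of the fiber of $\pi_J$. They form a basis of $\bH$ over $H^*(X^J,\Omega^*)$. This is the Leray-Hirsch theorem, which follows from the K\"unneth formula applied locally on $X^J$.

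For $J=\{i\}$ the basis is $1,\eta_i$, where $\eta_i$ has degree one on the fibers. Define $D_i(a+\eta_ib)=b$ for $a,b$ in the image of $\pi_i^*$. Then $D_i$ has bidegree $(-1,-1)$, preserves weights, and satisfies $D_i^2=0$. Its kernel is the image of $\pi_i^*$, and it is linear over this kernel. The $s_i$-invariant polynomials in the Chern classes are polynomials in Chern classes of bundles on $X^{\{i\}}$. Hence $D_i$ acts on polynomials in the Chern classes as the usual divided difference. Taking $J=\{i,j\}$ shows that the $D_i$ satisfy the braid relations. We obtain operators $D_w$ such that $D_vD_w=D_{vw}$ if lengths add, and $D_vD_w=0$ otherwise.

By the Cousin complex of $X^{\{i\}}$, the kernel of $D_i$ on $\bH_0$ is spanned by the $\xi_w$ with $ws_i>w$. So $\cH_0=\CC$. By induction on $k$, the map $\xi\mapsto(D_w\xi)_{\ell(w)=k}$ is injective on $\bH_0^{k,k}$. It is bijective by a dimension count. Thus $\bH_0$ has a homogeneous basis $\zeta_w$ with $D_v\zeta_w=\delta_{vw}$ whenever $\ell(v)\ge\ell(w)$.

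Suppose $\sum\zeta_wa_w=0$ with $a_w\in\cH$ not all zero. Applying $D_w$ for a longest $w$ with $a_w\ne0$ gives a contradiction. So the multiplication map is injective. Now let $a\in\bH$ be nonzero, and let $k$ be the largest length of a $w$ with $D_wa\ne0$. Then $D_wa\in\cH$ for $\ell(w)=k$. The difference $a-\sum_{\ell(w)=k}\zeta_wD_wa$ is killed by every $D_v$ with $\ell(v)\ge k$. Surjectivity follows by induction on $k$.

Finally, by \eqref{eq:cell} the cell $X_w$ contributes to $\sum(-1)^{p+q}t^p\ch\bH^{p,q}$ the term:
\[
\prod_{\alpha\in\Phi^+\setminus\Phi_w}\left(\frac{1-te^\alpha}{1-e^\alpha}\right)^{\mult\alpha}\prod_{\alpha\in\Phi_w}\frac{t-e^\alpha}{1-e^\alpha}=w\left(\frac{\Delta_t}{\Delta}\right).
\]
Sum over $w$, divide by $P(t)$, and compare with \eqref{eq:mdef}.
\end{proof}

\section{Vanishing Above the Diagonal}\label{sect:vanishing}

\subsection{Adding contractions}
Let $\fg[\ep]=\fg\oplus\ep\fg$ be the graded Lie algebra with $\ep$ of degree $1$ and $\ep^2=0$. Its link with Hall-Littlewood functions is well known; see \cite{FGT,KKM}. It acts on $\Omega^*_X$, with $\fg$ acting by Lie derivatives and $\ep\fg$ by contractions. This makes $\cC$ a differential graded $\fg[\ep]$-module, in which $\cC^{p,q}$ has degree $q-p$.

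For $K\subset I$ and a differential graded $\fn_K[\ep]$-module $Y$, write:
\[
\cT(Y)=\Lambda\fn_K^*\otimes S\fn_K^*\otimes Y
\]
for the Chevalley-Eilenberg complex of $\fn_K[\ep]$. Its differential is the sum of three terms: the differential for $\fn_K$, the operator $\sum_az_a\,(\ep x_a)$, and the differential of $Y$. In $\cT(\cC)$, the summand $\Lambda^k\otimes S^m\otimes\cC^{p,q}$ has degree $k+q-p$. The differential preserves the weight and the number $m+p$. When both are fixed, the complex is finite-dimensional, so all the filtrations used below are finite.

The next lemma is a cohomological form of the support argument in \cite[\S3.3]{MPW}.

\begin{Lemma}\label{lem:acyclic}
Let $\lambda\in\cA$ be nonzero, and let $K$ be a connected component of its support. Then $\cT(\cC)_{-\lambda}$ is acyclic.
\end{Lemma}

\begin{proof}
It suffices to treat each $\cC_w$. Put $\fa=\fn_K\cap w\fn$. The module $\Omega^*(N_w)$ is the graded dual of the enveloping algebra of $(\fn\cap w\fn)[\ep]$. By the PBW theorem it is cofree over $\fa[\ep]$. Hence $H^*(\fa[\ep];\cC_w)=Z\otimes\mathcal D_w$, where the weights of $Z$ are negatives of sums of positive roots outside $\Phi_K$.

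The first page of the Hochschild-Serre spectral sequence for $\fa[\ep]\subset\fn_K[\ep]$ is $H^*(\fa[\ep];Z'\otimes\cC_w)$, where $Z'$ is the space of cochains on $(\fn_K/\fa)[\ep]$. The weights of $Z'$ and of $\mathcal D_w$ are negatives of sums of roots in $\Phi_w$. Filtering $Z'$ by weight, we see that this page vanishes in weight $-\lambda$ unless $\lambda$ is a sum of roots in $\Phi_w$ and positive roots outside $\Phi_K$.

Suppose that $\lambda$ is such a sum. Each summand has connected support, contained in the support of $\lambda$. So each summand either lies in $\Phi_K$ or has support disjoint from $K$. It follows that $\lambda_K$ is a sum of roots in $\Phi_w$, and so $w^{-1}\lambda_K<0$. This is impossible, since $\lambda_K\in\cA$.
\end{proof}

Keep $\lambda$ and $K$ as in the lemma. Let $\cT^+\subset\cT(\cC)_{-\lambda}$ be the subcomplex where $m>0$. The quotient computes the $\fn_K$-cohomology of $\cC$ in weight $-\lambda$. By \eqref{eq:GL} for $\fg_K$, this cohomology consists of the $\fn_K$-invariants in $\bH_{-\lambda}$. The lemma therefore gives an isomorphism, compatible with the grading by $m+p$:
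\begin{equation}\label{eq:connecting}
\bigoplus_{q-p=r}\left(\bH^{p,q}_{-\lambda}\right)^{\fn_K}\cong H^{r+1}(\cT^+).
\end{equation}

\subsection{The vanishing theorem}

\begin{Theorem}\label{thm:vanish}
We have $H^q(X,\Omega^p)=0$ for $q>p$.
\end{Theorem}

\begin{proof}
We prove by induction on $\height\lambda$ that $\bH^{p,q}_{-\lambda}=0$ for $q>p$. This is known for $\lambda=0$. By the induction hypothesis, for $q>p$ the space $\bH^{p,q}_{-\lambda}$ consists of highest weight vectors. So we may assume $\lambda\in\cA$.

Choose a component $K$ of the support, and write $\lambda=\lambda_K+\beta$. Then $\beta$ is orthogonal to $Q_K$. Put:
\[
\cC'=\bigoplus_{\gamma\in Q_K^+}\cC_{-\beta-\gamma}.
\]
This is a differential graded $\fg_K[\ep]$-module, and $\cT(\cC)_{-\lambda}=\cT(\cC')_{-\lambda}$. After shifting weights by $\beta$, its cohomology is a direct sum of irreducible $\fg_K$-modules with highest weights $-\mu$, where $\mu\in\cA\cap Q_K^+$.

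\emph{Case 1: $K$ is of indefinite type.} Let $r\ge1$. Filter $\cT^+$ by $m$, and then by the canonical truncations of the Cousin complex. This shows that $H^{r+1}(\cT^+)$ vanishes provided that:
\[
H^k\left(\fn_K;S^m\fn_K^*\otimes\bH^{p,q}\right)_{-\lambda}=0\quad\text{whenever } m>0 \text{ and } k+q-p=r+1.
\]
Since $m>0$, only weights of $\bH^{p,q}$ strictly greater than $-\lambda$ contribute to this group. If $q>p$, there are no such weights, by induction. If $q\le p$, then $k\ge2$, and the group vanishes by Proposition \ref{prop:vanishing} for $\fg_K$ and $\lambda_K$. We conclude by \eqref{eq:connecting}.

\emph{Case 2: $K$ is of affine type.} Here we use an Eilenberg-Moore argument. Let $\delta$ and $\cE$ be as in Theorem \ref{thm:affine}. The irreducible modules above are now one-dimensional, so the cohomology of $\cC'$ lies in the weights $-\beta-n\delta$.

Choose cocycles representing the free generators of $\cE$. They define a quasi-isomorphism of algebras $\cE\to\bigoplus_n\cT(\CC)_{-n\delta}$. So for any subquotient $Y$ of $\cC'$, the complex:
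\[
\cT_\delta(Y)=\bigoplus_{n\ge0}\cT(Y)_{-\beta-n\delta}
\]
is a differential graded $\cE$-module. Let $\cE\otimes\Gamma\to\CC$ be the Koszul resolution. The generators of $\cE$ have degrees $0$ and $1$, so those of $\Gamma$ have degrees $-1$ and $0$. In particular $\Gamma$ lies in degrees $\le0$. The augmentations give a natural map:
\begin{equation}\label{eq:EM}
\cT_\delta(Y)\otimes_\cE(\cE\otimes\Gamma)\longrightarrow\bigoplus_{n\ge0}Y_{-\beta-n\delta}.
\end{equation}
It is a quasi-isomorphism when $Y$ is one-dimensional of weight $-\beta-n\delta$. Both sides are exact in $Y$ and preserve quasi-isomorphisms. Filtering by the canonical truncations of the Cousin complex and then by weight, we find that \eqref{eq:EM} is a quasi-isomorphism for $Y=\cC'$.

On the other hand, apply Lemma \ref{lem:acyclic} to $\beta+n\delta$ for each $n\ge1$. It shows that the projection $\cT_\delta(\cC')\to\cC_{-\beta}$ is a quasi-isomorphism. This projection is $\cE$-linear, with $\cE$ acting on the target through its augmentation. Therefore:
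\[
\bigoplus_{n\ge0}\bH_{-\beta-n\delta}\cong\bH_{-\beta}\otimes\Gamma.
\]
By induction $\bH_{-\beta}$ lies in degrees $\le0$. Hence so does $\bH_{-\lambda}$.
\end{proof}

\subsection{Explicit groups}

\begin{Theorem}\label{thm:explicit}
\leavevmode
\begin{enumerate}[(a)]
\item $\bH^{0,0}=\CC$, and $\bH^{p,0}=0$ for $p>0$.
\item $\bH^{1,1}\cong\CC^I\oplus\bigoplus_\lambda L(-\lambda)\otimes\cI^2_\lambda$, summed over the nonzero $\lambda\in\cA$ with connected support.
\item If $\lambda$ is minimal in $\cA\setminus\{0\}$, then $\cH^{p,p}_{-\lambda}\cong\cH^{p+1,p}_{-\lambda}\cong\cI^{p+1}_\lambda$, and all other $\cH^{p,q}_{-\lambda}$ vanish.
\end{enumerate}
\end{Theorem}

\begin{proof}
(a) The part of $\cT^+$ with $m+p=0$ is zero. So by \eqref{eq:connecting}, $\bH^{0,0}$ has no nonzero highest weight, and it equals $\CC$.

A global form $\omega$ is killed by every $D_i$ for degree reasons, so it is pulled back along every $\pi_i$. On the open cell $N$, the fibers of $\pi_i$ are the orbits of the left-invariant vector field $e_i$. Thus $\omega$ is killed by contraction with $e_i$ and by the Lie derivative along $e_i$. The $e_i$ generate $\fn$, so $\omega$ is killed by contraction with all of $\fn$. If $p>0$, this forces $\omega=0$.

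(b) Take the part of \eqref{eq:connecting} with $m+p=1$ and $r=0$. We have $\bH^{0,\bullet}=\CC$ by (a) and Theorem \ref{thm:vanish}. So:
\[
\left(\bH^{1,1}_{-\lambda}\right)^{\fn_K}\cong H^1(\fn_K;\fn_K^*)_{-\lambda}.
\]
The right side is zero unless $K$ is the whole support of $\lambda$. In that case the left side is the space of highest weight vectors. The right side is then $\cM^{1,1}_\lambda$, which is isomorphic to $\cI^2_\lambda$ by Theorem \ref{thm:strong} or Theorem \ref{thm:affine}.

(c) By minimality, $\lambda$ has connected support, and $\bH$ has no weights strictly between $-\lambda$ and $0$. So $\bH_{-\lambda}$ consists of highest weight vectors, and the inclusion $\cC_0\subset\cC$ is a quasi-isomorphism in all weights greater than $-\lambda$. We may therefore replace $\cC$ by the trivial $\fn[\ep]$-module $\cC_0=\bH_0$ when computing $H^*(\cT^+)$. Also $\cM^{*,0}_\lambda=0$ by \eqref{eq:GL}. Then \eqref{eq:connecting} gives:
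\[
\bH^{p,q}_{-\lambda}\cong\bigoplus_k\bH_0^{k,k}\otimes\cM_\lambda^{q-p+1,\,p-k}.
\]
Compare Poincar\'e series with those in Theorem \ref{thm:split}, and cancel the factor coming from $\bH_0$. This gives $\cH^{p,q}_{-\lambda}\cong\cM_\lambda^{q-p+1,\,p}$. If $\lambda$ is indefinite, apply Theorem \ref{thm:strong}. Otherwise $\lambda=\delta$ for an affine subdiagram, and $\cM_\delta$ is spanned by generators from Theorem \ref{thm:affine}.
\end{proof}

The coordinate dual to $e_j$ is an invariant function on $\fn$. Taking a monomial in these coordinates shows that $\cI^p_\lambda\ne0$ for $p=\height\lambda$. So by (c), whenever $W$ is infinite, some $H^{p-1}(X,\Omega^p)$ is nonzero, and the Hodge theorem fails.

\section{Consequences for $\m$}\label{sect:consequences}

For $\lambda\in\cA$, let $W_\lambda(t)$ be the Poincar\'e series of its stabilizer, and let:
\[
\cP_\lambda=\frac1{W_\lambda(t)}\sum_{w\in W}w\left(e^\lambda\frac{\Delta_t}{\Delta}\right)
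\]
be the Hall-Littlewood function. Viswanath \cite{Vis} proved that an irreducible character expands in Hall-Littlewood functions with Lusztig's $t$-analogues of weight multiplicity as coefficients. For the trivial module this reads $1=\sum_{\lambda\in\cA}c_\lambda(t)\cP_\lambda$.

\begin{Theorem}\label{thm:m}
\leavevmode
\begin{enumerate}[(a)]
\item Suppose that every nonzero element of $\cA$ is indefinite, as happens in rank two hyperbolic type. Then:
\[
\m^{-1}\frac{\Delta_{t,\imag}}{\Delta_{\imag}}=1+(1-t)\sum_{\lambda\in\cA\setminus\{0\}}E_\lambda(t)\,\cP_\lambda,
\]
and each $E_\lambda$ has nonnegative coefficients.
\item For any $\fg$ and any positive imaginary root $\lambda$, the coefficient of $t$ in $\chi_\lambda$ is $\mult\lambda-\dim H^1(X,\Omega^1)_{-\lambda}$.
\item For any $\fg$ and any minimal $\lambda\in\cA\setminus\{0\}$, we have $\chi_\lambda=\sum_m\dim\cI_\lambda^{m+1}\,(1+t+\dots+t^{m-1})$.
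\end{enumerate}
\end{Theorem}

\begin{proof}
By \eqref{eq:mdef}, the left side of (a) is $\cP_0$. So (a) follows from Viswanath's expansion and Theorem \ref{thm:strong}.

By Theorem \ref{thm:split}, the Euler characteristic of $\cH$ is $\prod_{\lambda,n}(1-t^ne^\lambda)^{k(\lambda,n)}$, taken over the positive imaginary roots $\lambda$, where:
\[
\sum_nk(\lambda,n)t^n=(1-t)^2\chi_\lambda-(1-t)\mult\lambda.
\]
Here $k(\lambda,0)=0$, so the coefficient of $t$ in the product is $-\sum_\lambda k(\lambda,1)e^\lambda$. By Theorems \ref{thm:vanish} and \ref{thm:explicit}(a), this equals $\ch\cH^{1,1}$, which agrees with $\ch\bH^{1,1}$ in nonzero weights. This proves (b).

For minimal $\lambda$, the coefficient of $e^\lambda$ in the product is $-\sum_nk(\lambda,n)t^n$. By Theorem \ref{thm:explicit}(c) it equals $(1-t)E_\lambda$. Hence $(1-t)\chi_\lambda=\mult\lambda-E_\lambda(t)$. Setting $t=1$ gives $\mult\lambda=E_\lambda(1)$, and (c) follows.
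\end{proof}

\appendix

\section{Examples of the polynomial $E_\lambda$}

The following values come from the formula $E_\lambda=c_\lambda/(t-1)$. The Cartan matrix is $\left[\begin{smallmatrix}2&-3\\-3&2\end{smallmatrix}\right]$.
\[
\begin{array}{ccl}
\lambda&\mult\lambda&E_\lambda(t)\\ \hline
(1,1)&1&t\\
(2,2)&1&t+t^3\\
(3,2)&2&t^2+t^4\\
(3,3)&3&t+t^2+t^3+t^5\\
(4,3)&4&t^2+t^3+t^4+t^6\\
(4,4)&6&2t+t^2+2t^3+t^4+t^5+t^7
\end{array}
\]
The coefficients of $t$ show that $H^1(X,\Omega^1)$ contains $L(-(n,n))$ once for $n=1,2,3$ and twice for $n=4$. In weight $-(4,4)$ these modules contribute dimensions $12+6+2+2=22$. Theorem \ref{thm:m}(b) then gives $6-22=-16$ for the coefficient of $t$ in $\chi_{(4,4)}$. This agrees with the table in \cite[Appendix A]{MPW}.

\end{document}
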